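\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\CR}{\mathcal R}
\newcommand{\FF}{\mathfrak F}
\newcommand{\inte}{\operatorname{int}}

\title{Closing lemma, stability theorem and Palis' dichotomy for time-periodic parabolic equations on $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Poincar\'e map of a dissipative equation
\[
u_t=u_{xx}+f(t,x,u,u_x),\qquad t>0,\ x\in S^1=\R/2\pi\Z,
\]
where $f$ is periodic in $t$. Such equations can be chaotic. For every smooth $f$, we show that the whole chain recurrent set is conjugate to an invariant set of a time-periodic planar vector field. Apart from periodic points of bounded period, it lies on a locally invariant, normally hyperbolic $C^1$ surface. Moreover, every $C^1$-small perturbation of the dynamics on this surface is produced exactly by a $C^1$-small perturbation of $f$.

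From this we deduce, within the class of these equations, the $C^1$ closing lemma, the generic density of periodic solutions in the chain recurrent set, and the hyperbolicity of structurally stable chain recurrent sets. We also prove Palis' dichotomy: every equation is a $C^1$ limit of equations which are hyperbolic or have a homoclinic tangency. For an open and dense set of $f$, either every solution converges to one of finitely many hyperbolic periodic solutions, or there is a horseshoe.
\end{abstract}

\section{Introduction}

This paper is concerned with the long-time dynamics of
\begin{equation}\label{eq}
u_t=u_{xx}+f(t,x,u,u_x),\qquad t>0,\ x\in S^1=\R/2\pi\Z,
\end{equation}
where $f$ has period $1$ in $t$. Put $\T=\R/\Z$. Let $\FF$ be the set of $C^1$ functions $f:\T\times S^1\times\R\times\R\to\R$ which satisfy the usual dissipativity conditions
\begin{equation}\label{diss}
uf(t,x,u,0)<0\ \text{ for large }|u|,\qquad |f(t,x,u,p)|\le c(|u|)(1+|p|^\beta),
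\end{equation}
with some continuous $c$ and some $\beta\in[0,2)$. We give $\FF$ the Whitney $C^1$ topology. It is a Baire space, in which the smooth (that is, $C^\infty$) functions are dense.

Let $X=H^{2\alpha}(S^1)$ with $\frac34<\alpha<1$, so that $X\hookrightarrow C^1(S^1)$. The Poincar\'e map $P=P_f:u(0)\mapsto u(1)$ is a $C^1$ map of $X$. It has a compact global attractor $\A$, on which it is a homeomorphism (see \cite{He,Po}). We denote by $\CR=\CR(f)$ the chain recurrent set of $P|_\A$. This set contains all $\omega$-limit sets, and hence all minimal sets. The periodic points of $P$ correspond to the solutions of \eqref{eq} with integer periods.

For autonomous $f$, Fiedler and Mallet-Paret \cite{FM} proved a Poincar\'e--Bendixson theorem. Using it and the transversality results of Czaja and Rocha \cite{CRo}, Joly and Raugel \cite{JR1} showed that the generic autonomous equation is Morse--Smale.

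For time-periodic $f$, Sandstede and Fiedler \cite{SF} realized every time-periodic planar vector field on an invariant plane of some equation \eqref{eq}. Thus chaos occurs. In the other direction, Tere\v{s}\v{c}\'ak \cite{Te} proved that each single $\omega$-limit set of $P$ is homeomorphic to a subset of the plane. More is known when $f=f(t,u,u_x)$ does not depend on $x$: see \cite{SF,SWZ3} for limit sets and nonwandering points, and \cite{SZ} for the Morse--Smale property. Recently, Cheng, Zhang and Zhou \cite{CZZ} obtained, for semiflows with nested invariant cones, an embedding theorem for each connected component of the Birkhoff center.

For almost periodic $f=f(t,u,u_x)$, Shen, Wang and Zhou \cite{SWZ1} described the minimal sets under hypotheses which require a center space of dimension at most two. These hypotheses were removed in \cite{SWZ2}. When $f$ depends on $x$, it is shown in \cite{SWZ1} that stable and linearly stable minimal sets embed residually into forced planar flows.

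All of these works ask to what extent the recurrent dynamics of \eqref{eq} is that of a planar system. Topological embeddings of individual invariant sets answer only part of this question. They do not say how the dynamics changes with $f$, and so they do not describe a typical equation. Joly and Raugel \cite[Section 5]{JR2} discuss the program of carrying the generic theory of finite-dimensional systems over to parabolic equations. The basic obstacle is that a perturbation of $f$ is not local in $X$: it acts on every function whose $1$-jet meets its support.

Here we carry out this program for time-periodic equations \eqref{eq}, with no symmetry, stability or spectral hypothesis. We first show that, for every smooth $f\in\FF$,

\medskip
\noindent$\bullet$ {\it The map $u\mapsto(u(0),u_x(0))$ conjugates $P|_\CR$ to the restriction of the time-one map of a time-periodic $C^1$ planar vector field. Except for a set of periodic points of bounded period, $\CR$ lies on a locally invariant, normally hyperbolic $C^1$ surface (see Theorems \ref{structure} and \ref{surface}).}

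\medskip
\noindent$\bullet$ {\it Every $C^1$-small perturbation of the dynamics on this surface is realized by a $C^1$-small perturbation of $f$ (see Theorem \ref{realize}).}

\medskip
\noindent We then obtain our main results.

\medskip
\noindent$\bullet$ {\it A recurrent orbit of a smooth equation can be closed by a $C^1$-small perturbation of $f$. For generic $f\in\FF$, hyperbolic periodic points are dense in $\CR(f)$ (see Theorem \ref{closing}).}

\medskip
\noindent$\bullet$ {\it Every $f\in\FF$ can be approximated by nonlinearities with a hyperbolic chain recurrent set or with a homoclinic tangency. On an open and dense subset of $\FF$, either every solution converges to one of finitely many hyperbolic periodic solutions, or there is a transverse homoclinic orbit (see Theorem \ref{palis}).}

\medskip
\noindent$\bullet$ {\it If $f$ is smooth and the dynamics on $\CR(f)$ is structurally stable in $\FF$, then $\CR(f)$ is hyperbolic (see Theorem \ref{stab}).}

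\medskip
For surface diffeomorphisms, the last three statements are theorems of Pugh \cite{Pu} and Bonatti and Crovisier \cite{BC1}, of Pujals and Sambarino \cite{PS}, who proved this case of a conjecture of Palis \cite{Pa}, and of Ma\~n\'e \cite{Ma}. We use that theory and do not reprove it. What is new is the reduction which makes it available for \eqref{eq}. We know of no earlier results of this kind for a class of parabolic equations with chaotic dynamics, when only the nonlinearity may be perturbed.

Three earlier ideas enter the reduction. The combination of the zero number with exponential separation goes back to \cite{Te,CLM}. The construction of a center manifold for a compact invariant set follows the finite-dimensional work of Chow, Liu and Yi \cite{CLY} and, more closely, of Bonatti and Crovisier \cite{BC2}. Our realization formula is a nonlinear version of the one in \cite{SF}. Periodicity is essential in Lemma \ref{alt}, where a solution is compared with its own time translates, and we make no claim about almost periodic $f$.

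Section 2 collects the known results that we use. Section 3 studies the zero number on $\CR$. Section 4 constructs the invariant surface and realizes its perturbations. Section 5 proves the results on generic dynamics and stability.

\section{Notations and Preliminary Results}

\subsection{Chain recurrence and hyperbolicity}

Let $T$ be a homeomorphism of a compact metric space. An $\varepsilon$-chain is a sequence $y_0,\dots,y_k$, $k\ge1$, with $d(Ty_j,y_{j+1})<\varepsilon$. A point is {\it chain recurrent} if it is joined to itself by an $\varepsilon$-chain for every $\varepsilon>0$. Two such points lie in the same {\it chain class} if they are joined in both directions for every $\varepsilon$. We call $T$ chain recurrent if all points are, and {\it chain transitive} if in addition there is only one class. The following facts are standard (see \cite{Co,Ak}).

\begin{lemma}\label{conley}
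{\rm(i)} $T$ and its powers have the same chain recurrent set. The restriction of $T$ to this set is chain recurrent, and its restriction to a class is chain transitive. Each class has arbitrarily small invariant neighborhoods which are open and closed in the chain recurrent set.

{\rm(ii)} A product of two chain recurrent homeomorphisms is chain recurrent. A chain transitive one has no nonempty proper invariant subset which is open and closed.

{\rm(iii)} Let $T$ be chain recurrent and let $Q$ be closed and invariant. Suppose that $Q$ has a neighborhood $N$ such that every point whose forward orbit stays in $N$ belongs to $Q$. Then $Q$ is a repeller, and therefore it is open. Likewise, $Q$ is open if this holds for backward orbits.
\end{lemma}

A compact invariant set of $P$ is {\it hyperbolic} if $DP$ has an exponential dichotomy over it. An orbit homoclinic to a hyperbolic periodic orbit is a {\it tangency} if the linearization along it has a nonzero solution bounded on $\Z$. Otherwise it is {\it transverse}. Hyperbolic periodic orbits and transverse homoclinic orbits persist under $C^1$-small perturbations, and the latter produce horseshoes \cite{SW}. The continuation of a hyperbolic periodic orbit is the only full orbit in a fixed neighborhood of it.

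Each $f\in\FF$ has a neighborhood on which \eqref{diss} holds uniformly, so that the attractors lie in one compact subset of $X$. As $f'\to f$, we have $P_{f'}\to P_f$ in $C^1$ near this set. It follows that $\A$ and $\CR$ are upper semicontinuous in $f$: any neighborhood of $\CR(f)$ contains $\CR(f')$ for all $f'$ near $f$.

\subsection{Zero number and Floquet bundles}

Let $f\in\FF$ be smooth. For $u\in\A$, let $u(t)$, $t\in\R$, be the bounded solution through $u$ at time $0$. We let $P$ act on pairs $\omega=(u,v)\in\A\times\A$ componentwise, and identify $\A$ with the diagonal $\Delta$. The difference $u(t)-v(t)$ solves
\begin{equation}\label{lin}
w_t=w_{xx}+a^\omega(t,x)w_x+b^\omega(t,x)w,
\end{equation}
where $a^\omega$ and $b^\omega$ are the averages of $f_p$ and $f_u$ over the segment from $(v,v_x)$ to $(u,u_x)$. Let $\Psi^k(\omega)$ be the solution operator of \eqref{lin} from time $0$ to time $k$. It is injective and compact for $k\geq1$, and $\Psi^k(u,u)=DP^k(u)$. We write $z(w)$ for the number of zeros of a function $w$ on $S^1$.

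\begin{lemma}[\cite{An}]\label{zero}
Let $w$ be a nontrivial solution of \eqref{lin} on an open time interval. Then $z(w(t))$ is finite and nonincreasing. It drops exactly at the times when $w(t)$ has a multiple zero, and these times are isolated.
\end{lemma}

\begin{lemma}\label{floquet}
There are subspaces $W_n(\omega)$, with $\dim W_0=1$ and $\dim W_n=2$ for $n\ge1$, and splittings
\[
X=E_n(\omega)\oplus F_n(\omega),\qquad E_n=W_0\oplus\dots\oplus W_n,\qquad F_{n}=W_{n+1}\oplus F_{n+1},
\]
whose projections are continuous in $\omega$, with the following properties.

{\rm(i)} $\Psi^1(\omega)W_n(\omega)=W_n(P\omega)$ and $\Psi^1(\omega)F_n(\omega)\subset F_n(P\omega)$.

{\rm(ii)} A nontrivial solution starting in $W_n$ extends to $t\in\R$ and always has exactly $2n$ zeros, all simple. A nontrivial solution bounded on $\R$ starts in $E_n$ if and only if $z\le2n$ at all times. A nontrivial solution starts in $F_n$ if and only if $z>2n$ at all positive times.

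{\rm(iii)} There are $C_n>0$ and $\lambda_n<1$ such that, for all $\omega$ and all $k\ge0$,
\[
\|\Psi^k(\omega)|_{F_n}\|\,\|(\Psi^k(\omega)|_{E_n})^{-1}\|\le C_n\lambda_n^k.
\]
\end{lemma}

\begin{proof}
See \cite[Section 9]{CLM}, and also \cite[Section 2.4]{SWZ1}. The statements pass from $L^2$ to $X$ by parabolic smoothing.
\end{proof}

We call a compact invariant subset of $\A$ {\it $n$-contracting} if $\|\Psi^m|_{F_n}\|<\frac12$ on it for all large $m$. We call it {\it $n$-expanding} if $\|(\Psi^m|_{E_n})^{-1}\|<\frac12$ on it for all large $m$. In each case one value of $m$ suffices, so these properties pass to all compact invariant sets in a small neighborhood.

\subsection{Diffeomorphisms of surfaces}

Let $h$ be an orientation preserving $C^1$ diffeomorphism of $S^2=\R^2\cup\{\infty\}$. Closeness of diffeomorphisms is meant in $C^1$. For compact $D\subset S^2$, let $\CR_D(h)$ be the chain recurrent set of the restriction of $h$ to $\bigcap_{k\in\Z}h^k(D)$. It is upper semicontinuous in $h$. An invariant splitting into lines $E\oplus F$ is {\it $m$-dominated} if $\|Dh^k|_E\|\le\frac12\|Dh^k|_F\|$ for all $k\ge m$. This property passes to limits. A dominated splitting on a compact invariant set extends to nearby invariant sets of nearby diffeomorphisms. We use the following theorems.

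\begin{itemize}
\item[(S1)] (Closing lemmas \cite{Pu,Ma}.) Let $\xi$ be recurrent and let $U$ be a neighborhood of its orbit closure. Then there are diffeomorphisms arbitrarily close to $h$ with a periodic orbit in $U$ which passes arbitrarily close to $\xi$. If $\mu$ is an ergodic measure, there are periodic orbits of diffeomorphisms $h_k\to h$ which converge to $\mu$ as measures and to $\operatorname{supp}\mu$ as sets.

\item[(S2)] (Franks \cite{Fr}.) A small perturbation of $Dh$ along a periodic orbit is realized by a nearby diffeomorphism with the same orbit. The required smallness is independent of the orbit and locally uniform in $h$. Near a nonhyperbolic periodic orbit, an arbitrarily small perturbation creates an arc of periodic points with a common period.

\item[(S3)] (Kupka--Smale; Crovisier \cite{Cr}.) For a $C^r$-generic diffeomorphism, $r\ge1$, all periodic orbits are hyperbolic. For a $C^1$-generic one, every compact chain transitive set is a Hausdorff limit of periodic orbits.

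\item[(S4)] (Pliss \cite{Pl}; Ma\~n\'e \cite[Section II]{Ma}.) Suppose that, for some $\varepsilon>0$, the orbits in a family of periodic orbits of $h$ stay hyperbolic under all $\varepsilon$-perturbations of $Dh$ along them. Then the family has finitely many sinks and sources, and the closure of its saddles has a dominated splitting.

\item[(S5)] (Gourmelon \cite{Go}; see also \cite{PS,BCF}.) For each neighborhood $\mathcal V$ of $h$ there are a neighborhood $\mathcal V'\subset\mathcal V$ of $h$ and an integer $m$ with the following property. Let $O$ be a saddle orbit of some $h'\in\mathcal V'$, of period at least $m$, whose hyperbolic splitting is not $m$-dominated. Then, for each neighborhood $U$ of $O$, some element of $\mathcal V$ has a saddle with an orbit of homoclinic tangency, both contained in $U$.

\item[(S6)] (Pujals and Sambarino \cite[Theorem B]{PS}.) Let $h$ be $C^2$. Consider a compact invariant subset of the nonwandering set which has a dominated splitting and whose periodic points are all hyperbolic saddles. It is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles, whose return maps are conjugate to irrational rotations.
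\end{itemize}

\section{Structure of the Chain Recurrent Set}

Throughout this section $f\in\FF$ is smooth. Our aim is the following theorem.

\begin{theorem}\label{structure}
The set $\CR$ is a disjoint union of compact invariant sets $\CR_0,\dots,\CR_\ell$, some possibly empty, with the following properties.
\begin{itemize}
\item[{\rm(1)}] $\CR_N$ is $N$-contracting and, if $N\ge1$, it is $(N-1)$-expanding.
\item[{\rm(2)}] There is a locally constant, $P$-invariant function $\nu:\CR\times\CR\to\{0,1,2,\dots\}$, equal to $N$ on the diagonal of $\CR_N$, such that
\[
u-v\in W_{\nu(u,v)}(u,v)\qquad\text{for all }u,v\in\CR.
\]
In particular, if $u\ne v$, then $u(t)-v(t)$ has only simple zeros for all $t\in\R$.
\item[{\rm(3)}] Some power of $P$ is the identity on $\CR_0$.
\end{itemize}
\end{theorem}

\begin{remark}
By (1), $\CR_N$ is partially hyperbolic with center bundle $W_N$. The center has dimension at most two, and when it has dimension two the strong unstable bundle has odd dimension. This is the counterpart, in terms of dominated splittings, of the spectral hypothesis in \cite{SWZ1}. Here it holds automatically.
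\end{remark}

We need two lemmas. The first one will be applied to three different sets of pairs.

\begin{lemma}\label{key}
Fix $n\ge0$. Let $Z\subset\A\times\A$ be a compact invariant set such that $P|_Z$ is chain recurrent. Suppose that $Z\cap\Delta$ is the disjoint union of an $n$-expanding set $\Delta^u$ and an $n$-contracting set $\Delta^s$. Then $Z$ is the disjoint union of compact invariant sets $Z^F\supset\Delta^u$ and $Z^E\supset\Delta^s$ such that $u-v\in F_n(u,v)$ on $Z^F$ and $u-v\in E_n(u,v)$ on $Z^E$.
\end{lemma}

\begin{proof}
Write $d(\omega)=\|u-v\|$. Let $B^E$ and $B^F$ be the sets of $\omega\in Z$ with $u-v\in E_n(\omega)$ and $u-v\in F_n(\omega)$, respectively. They are compact, and they are invariant because $\Psi^1$ is injective and preserves the splitting.

Choose $m$ large and then $\delta>0$ small. The set $\{\omega\in Z:d(\omega)<2\delta\}$ is then the union of open neighborhoods $N^s$ of $\Delta^s$ and $N^u$ of $\Delta^u$, with disjoint closures, such that
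\begin{equation}\label{halves}
\|\Psi^m|_{F_n}\|<\tfrac12\ \text{ on }N^s,\qquad
\|(\Psi^m|_{E_n})^{-1}\|<\tfrac12\ \text{ on }N^u,\qquad P^m(N^s)\cap N^u=\emptyset.
\end{equation}
We shall use the following observation.
\begin{itemize}
\item[$(*)$] $B^F$ has a neighborhood in which $d\ge\delta$ implies $z(u-v)>2n$, and $B^E$ has a neighborhood in which $d\ge\delta$ implies $z(u-v)\le2n$.
\end{itemize}
Indeed, for a pair in $B^F\setminus\Delta$, choose a positive time at which the difference has only simple zeros. There are more than $2n$ of them. The same holds for nearby pairs, and so $z>2n$ at time $0$ for these pairs. For $B^E\setminus\Delta$ use a negative time.

{\it Step 1.} By \eqref{halves}, the forward orbit of each point of $B^F\cap N^s$ converges to $\Delta^s$. Let $Z^F$ be the set of points of $B^F$ whose forward orbit does not converge to $\Delta^s$, or equivalently never meets $N^s$. It is compact and invariant, and it contains $\Delta^u$.

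Take a neighborhood of $Z^F$ on which the first part of $(*)$ holds and which misses the compact set $N^s\cap\{d\le\delta\}$. Let the forward orbit of $\omega$ stay in it. If $\omega\notin B^F$, then $z(u(t)-v(t))\le2n$ for large $t$, by Lemma \ref{floquet}(ii). Hence $d(P^k\omega)<\delta$, and so $P^k\omega\in N^u$, for all large $k$. The $E_n$-component of the difference is nonzero, so it grows exponentially by \eqref{halves}. This is impossible in $\A$. Thus $\omega\in B^F$, and then $\omega\in Z^F$. By Lemma \ref{conley}(iii), $Z^F$ is open in $Z$.

{\it Step 2.} The set $Z^E=B^E\setminus Z^F$ is therefore compact and invariant, and it contains $\Delta^s$. Since $Z^F$ does not depend on $\delta$, we may decrease $\delta$ so that $N^u\subset Z^F$. Take a neighborhood of $Z^E$ on which the second part of $(*)$ holds and which misses $Z^F$. Let the backward orbit of $\omega$ stay in it. If $\omega\notin B^E$, then $z>2n$ at all sufficiently negative times. Hence $P^{-k}\omega\in N^s$ for all large $k$. By \eqref{halves}, the $F_n$-component of $u-v$ is $O(2^{-j})$ for every $j$. So it vanishes, a contradiction. Thus $\omega\in Z^E$, and $Z^E$ is open by Lemma \ref{conley}(iii).

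{\it Step 3.} The set $Z'=Z\setminus(Z^E\cup Z^F)$ is compact, invariant and disjoint from $\Delta$. Suppose that $\omega\in Z'$, and let $\omega'\in Z'$ be a limit point of its forward orbit. The zero number along $\omega$ is eventually constant. The zero number along $\omega'$ has this same value whenever the zeros are simple, so it is constant. By Lemma \ref{floquet}(ii), $\omega'\in B^E\cup B^F$. As its orbit stays away from $\Delta$, we get $\omega'\in Z^E\cup Z^F$, a contradiction. Hence $Z'=\emptyset$.
\end{proof}

\begin{lemma}\label{alt}
For each $n\ge0$, every chain class $C$ is $n$-expanding or $n$-contracting.
\end{lemma}

\begin{proof}
By Lemma \ref{floquet}(iii), each periodic orbit has at least one of the two properties. Suppose that a periodic orbit $O\subset C$ has both. Apply Lemma \ref{key} to $Z=O\times C$, once with $\Delta^u=\emptyset$ and once with $\Delta^s=\emptyset$. For pairs of $Z$ near the diagonal we get $u-v\in E_n\cap F_n=\{0\}$. So $O$ is open in $C$, whence $C=O$ and we are done. From now on we assume that no periodic orbit in $C$ has both properties.

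For $k\ge1$, the set $Z_k=\{(P^ku,u):u\in C\}$ is chain transitive. It meets $\Delta$ in the fixed points of $P^k|_C$. Among these points, the two properties are open and complementary. They therefore define compact invariant sets $\Delta^u$ and $\Delta^s$, which are $n$-expanding and $n$-contracting by compactness. By Lemmas \ref{key} and \ref{conley}(ii), one of the following holds for each $k$:
\begin{itemize}
\item[(F$_k$)] $P^ku-u\in F_n(P^ku,u)$ for all $u\in C$, and no fixed point of $P^k|_C$ has an $n$-contracting orbit;
\item[(E$_k$)] $P^ku-u\in E_n(P^ku,u)$ for all $u\in C$, and no fixed point of $P^k|_C$ has an $n$-expanding orbit.
\end{itemize}

Suppose that $C$ is neither $n$-expanding nor $n$-contracting. By the semi-uniform subadditive ergodic theorem \cite{SS}, $C$ carries an invariant measure $\mu_1$ for which the exponential growth rate of $\|(\Psi^k|_{E_n})^{-1}\|$ is nonnegative, and an invariant measure $\mu_2$ for which that of $\|\Psi^k|_{F_n}\|$ is nonnegative. By Lemma \ref{floquet}(iii), for large $m$ the continuous functions
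\[
\phi_1(\omega)=\log\|\Psi^m(\omega)|_{F_n}\|,\qquad
\phi_2(\omega)=\log\|(\Psi^m(P^{-m}\omega)|_{E_n})^{-1}\|
\]
satisfy $\int\phi_1\,d\mu_1<0$ and $\int\phi_2\,d\mu_2<0$. Apply Birkhoff's theorem to each $\mu_i$, and Poincar\'e's recurrence theorem to $\mu_1\times\mu_2$. We obtain $(u_1,u_2)\in C\times C$, recurrent in both time directions, and $c,c'>0$ such that
\begin{equation}\label{birk}
\sum_{j=0}^{l-1}\phi_1(P^{jm}u_1)\le c'-2cl,\qquad
\sum_{j=0}^{l-1}\phi_2(P^{-jm}u_2)\le c'-2cl\qquad(l\ge1).
\end{equation}
We have $|\phi_i(v,u)-\phi_i(u,u)|<c$ when $\|v-u\|$ is small. Hence, by induction on $l$, there is $\delta>0$ such that, for $v\in\A$ and $l\geq 0$,
\begin{align*}
\|v-u_1\|<\delta,\ \ v-u_1\in F_n(v,u_1)&\ \Longrightarrow\ \|P^{lm}v-P^{lm}u_1\|\le\delta e^{c'-cl},\\
\|v-u_2\|<\delta,\ \ v-u_2\in E_n(v,u_2)&\ \Longrightarrow\ \|P^{-lm}v-P^{-lm}u_2\|\le\delta e^{c'-cl}.
\end{align*}
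Since $P$ is Lipschitz on $\A$, the distances at the intermediate times also decay exponentially.

Choose $k\ge1$ with $\|P^ku_i-u_i\|<\delta$ for both $i$. If (F$_k$) holds, then $(P^{jk}u_1)_{j\ge0}$ is a Cauchy sequence, and its limit is fixed by $P^k$. Being recurrent, $u_1$ is itself fixed by $P^k$. Its orbit is $n$-contracting by \eqref{birk}, contrary to (F$_k$). If (E$_k$) holds, the same argument in backward time shows that $u_2$ is fixed by $P^k$ and has an $n$-expanding orbit. This contradicts (E$_k$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
(1) The operators $\Psi^1(\omega)$ map the unit ball of the Hilbert space $X$ into one compact set. So they contract volumes of all sufficiently high dimensions, and no class is $n$-expanding for large $n$. Given a class $C$, let $N$ be the least $n$ for which it is not $n$-expanding. Then $C$ is $N$-contracting by Lemma \ref{alt}, and it is $(N-1)$-expanding if $N\ge1$. A small open and closed invariant neighborhood of $C$ in $\CR$ has the same properties. Cover $\CR$ by finitely many such neighborhoods, make them disjoint, and group them according to $N$.

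(2) For each $n$, apply Lemma \ref{key} to $Z=\CR\times\CR$, with $\Delta^s=\bigcup_{N\le n}\CR_N$ and $\Delta^u=\bigcup_{N>n}\CR_N$. We get partitions $Z=Z_n^E\cup Z_n^F$ into open and closed invariant sets. Since zero numbers are finite, each pair $\omega$ lies in some $Z_n^E$. Let $\nu(\omega)$ be the least such $n$. This function is locally constant and invariant, and it has the stated values on the diagonal. Finally, $u-v\in E_\nu\cap F_{\nu-1}=W_\nu$, where $F_{-1}=X$.

(3) The function $\nu$ vanishes near the diagonal of $\CR_0$. By the pigeonhole principle and the invariance of $\nu$, there is $k_0$ such that each $u\in\CR_0$ satisfies $\nu(P^ku,u)=0$ for some $1\le k\le k_0$. Then $P^ku-u$ is zero or has a strict sign. By the comparison principle, the same holds for $P^mu-u$, where $m=k_0!$. Suppose that $P^mu>u$. Then $P^m$ maps $Q=\{v\in\A:v\ge u\}$ into $\{v\in\A:v\ge P^mu\}$, which has positive distance from $u$ and from $\A\setminus Q$. So $u$ is not chain recurrent for $P^m$, a contradiction. The case $P^mu<u$ is symmetric.
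\end{proof}

\section{Invariant Surfaces and Realization of Planar Perturbations}

We keep $f$ smooth. Let $\pi:X\to\R^2$ be the evaluation of $(u,u_x)$ at $x=0$, and put
\[
Y=\ker\pi,\qquad \Lambda=\CR\setminus\CR_0,\qquad K=\pi\Lambda.
\]
By Theorem \ref{structure}(2), the map $u\mapsto\pi u(t)$ is injective on $\CR$ for every $t$.

\begin{theorem}\label{surface}
There is a compactly supported $C^1$ map $V:\T\times\R^2\to\R^2$ with the following properties, where $h$ is the time-one map of $\dot\xi=V(t,\xi)$.
\begin{itemize}
\item[{\rm(1)}] For every $u\in\CR$, the curve $\pi u(t)$ solves $\dot\xi=V(t,\xi)$. In particular, $\pi$ conjugates $P|_\CR$ to $h|_{\pi\CR}$.
\item[{\rm(2)}] There is a $C^1$ map $\sigma:\R^2\to X$ with $\pi\circ\sigma=\mathrm{id}$, $\sigma(K)=\Lambda$, and $P\circ\sigma=\sigma\circ h$ near $K$. Its image is tangent to $W_N$ along $\CR_N$ for $N\ge1$.
\end{itemize}
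\end{theorem}

We regard $h$ as a diffeomorphism of $S^2$.

\begin{theorem}\label{realize}
There is a compact neighborhood $D$ of $K$ such that to each diffeomorphism $h'$ close to $h$ one can assign $f'\in\FF$, with $f'=f$ for $h'=h$ and $f'\to f$ as $h'\to h$, so that the following hold.
\begin{itemize}
\item[{\rm(1)}] $P_{f'}\circ\sigma=\sigma\circ h'$ on $D$.
\item[{\rm(2)}] $\CR_D(h)=K$ and $\CR_D(h')\subset\inte D$. The set $\CR(f')$ is the disjoint union of $\sigma(\CR_D(h'))$ and a compact invariant set which lies in any given neighborhood of $\CR_0$ once $h'$ is close enough to $h$.
\item[{\rm(3)}] $\sigma$ maps hyperbolic subsets of $\CR_D(h')$ to hyperbolic sets of $P_{f'}$. A homoclinic orbit of a saddle in $\CR_D(h')$ is transverse if and only if its image is.
\end{itemize}
\end{theorem}

We first construct the surface, adapting the method of \cite{BC2} to a noninvertible map in infinite dimensions.

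\begin{lemma}\label{center}
There is a $C^1$ map $\sigma:\R^2\to X$, with $\pi\circ\sigma=\mathrm{id}$ and $\sigma(K)=\Lambda$, whose image is tangent to $W_N$ along $\CR_N$ for $N\geq1$, and such that $P\sigma(\xi)\in\sigma(\R^2)$ for all $\xi$ near $K$.
\end{lemma}

\begin{proof}
{\it Step 1: a tangent surface.} For $N\ge1$, the map $\pi:W_N(\omega)\to\R^2$ is an isomorphism by Lemma \ref{floquet}(ii). Its inverse $I(\omega)$ is continuous in $\omega$. For nearby $u,v\in\CR_N$, Theorem \ref{structure}(2) gives
\[
u-v=I(u,v)(\pi u-\pi v).
\]
Whitney's extension theorem, applied to the $Y$-component in $X\cong\R^2\times Y$, now gives a $C^1$ map $\sigma_0:\R^2\to X$ with $\pi\circ\sigma_0=\mathrm{id}$, $\sigma_0(\pi u)=u$ and $D\sigma_0(\pi u)=I(u,u)$ for $u\in\Lambda$.

{\it Step 2: coordinates and norms.} In the coordinates $u=\sigma_0(\xi)+w$, $w\in Y$, the map $P$ has the components
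\[
H(\xi,w)=\pi P(\sigma_0(\xi)+w),\qquad G(\xi,w)=P(\sigma_0(\xi)+w)-\sigma_0(H(\xi,w)).
\]
Put $h_0=H(\cdot,0)$. For $\xi\in K$ we have $G(\xi,0)=0$ and $D_\xi G(\xi,0)=0$, and $a(\xi)=Dh_0(\xi)$ is invertible. As $h_0$ is injective on $K$, it embeds a neighborhood of $K$.

For $\xi\in K$, the operator $L(\xi)=D_wG(\xi,0)$ represents the action of $DP$ on $X/W_N\cong Y$. The images of $F_N$ and $E_{N-1}$ split $Y$ invariantly, with continuous projections $\Pi^s(\xi)$ and $\Pi^u(\xi)$. Let
\[
M(\xi)=(L(\xi)|_{\Pi^u(\xi)Y})^{-1}\Pi^u(h_0\xi),
\]
so that $M(\xi)L(\xi)=\Pi^u(\xi)$ and $L(\xi)M(\xi)=\Pi^u(h_0\xi)$.

The cocycle $y\mapsto Ly$ on $Y$ is hyperbolic by Theorem \ref{structure}(1). The cocycle $A\mapsto LAa^{-1}$ on $\mathrm{Hom}(\R^2,Y)$ is hyperbolic by Lemma \ref{floquet}(iii). For each of them, choose continuous adapted norms $|\cdot|_\xi$, given by the maximum of the stable and unstable parts. Extend these norms continuously to a neighborhood of $K$. There is then $\lambda<1$ such that, for $\xi\in K$ and $\xi^\pm=h_0^{\pm1}\xi$, the operators
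\begin{align*}
\mathcal L_\xi(y^-,y^+)&=\Pi^s(\xi)L(\xi^-)y^-+M(\xi)y^+,\\
\mathcal L'_\xi(A^-,A^+)&=\Pi^s(\xi)L(\xi^-)A^-a(\xi^-)^{-1}+M(\xi)A^+a(\xi)
\end{align*}
satisfy
\begin{equation}\label{adapt}
|\mathcal L_\xi(y^-,y^+)|_\xi\le\lambda\max_\pm|y^\pm|_{\xi^\pm},\qquad
|\mathcal L'_\xi(A^-,A^+)|_\xi\le\lambda\max_\pm|A^\pm|_{\xi^\pm}.
\end{equation}

{\it Step 3: a graph transform.} We choose small positive numbers $\kappa$, $\varepsilon$, $\delta$, in this order. The constants in $O(\cdot)$ below are independent of all three. The symbol $o(1)$ refers to $\delta\to0$ with the earlier choices fixed.

Near $K$, choose $C^1$ fields of complementary projections $\tilde\Pi^s,\tilde\Pi^u$ and of operators $\tilde M=\tilde\Pi^u\tilde M$, which are $\varepsilon$-close on $K$ to $\Pi^s,\Pi^u,M$. For $\tilde\Pi^s$ one may take the Riesz projection of a smooth approximation of $\Pi^s$. Let $K_r$ be the closed $r$-neighborhood of $K$. Take a smooth $\chi:\R^2\to[0,1]$, equal to $1$ on $K_\delta$ and supported in $K_{2\delta}$, with $D\chi=O(1/\delta)$.

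Let $\Gamma$ be the set of $C^1$ maps $\gamma:\R^2\to Y$, supported in $K_{2\delta}$, such that
\[
|\gamma(\eta)|_\eta\le\varepsilon\delta,\qquad |D\gamma(\eta)|_\eta\le\kappa,\qquad \gamma=0\text{ and }D\gamma=0\text{ on }K.
\]
For $\gamma\in\Gamma$, the map $h_\gamma=H(\cdot,\gamma(\cdot))$ equals $h_0$ on $K$ and is $(O(\kappa)+o(1))$-close to it in $C^1$. So it embeds a fixed neighborhood of $K$, and its inverse is defined and uniformly Lipschitz on a fixed neighborhood of $K$. For $\eta\in K_{2\delta}$ put $\eta^\pm=h_\gamma^{\pm1}\eta$, and define $\mathcal T\gamma=\chi\Phi_\gamma$, where
\[
\Phi_\gamma(\eta)=\tilde\Pi^s(\eta)G(\eta^-,\gamma(\eta^-))+\tilde\Pi^u(\eta)\gamma(\eta)+\tilde M(\eta)\big[\gamma(\eta^+)-G(\eta,\gamma(\eta))\big].
\]

Let $\xi\in K$ be a point nearest to $\eta$. Then $\eta^\pm=\xi^\pm+O(\delta)$. Within $O(\delta)$ of $(\xi,0)$ we have $D_\xi G=o(1)$ and $D_wG=L(\xi)+o(1)$, and likewise near $(\xi^-,0)$. Since $ML=\Pi^u$, the two terms containing $\gamma(\eta)$ cancel to leading order. The derivatives of $\tilde\Pi^s,\tilde\Pi^u,\tilde M$ enter $D\Phi_\gamma$ only with factors $O(\delta)$. Hence
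\begin{align*}
\Phi_\gamma(\eta)&=\mathcal L_\xi(\gamma(\eta^-),\gamma(\eta^+))+(O(\varepsilon^2)+o(1))\delta,\\
D\Phi_\gamma(\eta)&=\mathcal L'_\xi(D\gamma(\eta^-),D\gamma(\eta^+))+O(\kappa^2+\varepsilon)+o(1).
\end{align*}
Also $\Phi_\gamma D\chi=O(\varepsilon)$, and $\Phi_\gamma$ and $D\Phi_\gamma$ vanish on $K$. By \eqref{adapt}, $\mathcal T$ maps $\Gamma$ into itself.

Let $\gamma_1,\gamma_2\in\Gamma$ be at uniform distance $d$. The corresponding points satisfy $\eta_1^\pm-\eta_2^\pm=O(d)$. So the same expansion gives
\[
\Phi_{\gamma_1}(\eta)-\Phi_{\gamma_2}(\eta)=\mathcal L_\xi\big((\gamma_1-\gamma_2)(\eta_1^-),(\gamma_1-\gamma_2)(\eta_1^+)\big)+(O(\kappa+\varepsilon)+o(1))d.
\]
Thus $\mathcal T$ is a contraction of the uniform closure $\bar\Gamma$, in the adapted supremum norm.

Now replace $D\gamma$, in the formula for $D(\mathcal T\gamma)$, by a continuous field $A$ supported in $K_{2\delta}$ with $|A(\eta)|_\eta\le\kappa$. For each $\gamma\in\bar\Gamma$, this defines a map of the set of such fields into itself, with Lipschitz constant $\lambda+O(\kappa+\varepsilon)+o(1)<1$. For fixed $A$, the result is continuous in $\gamma$. By the fiber contraction theorem, $\mathcal T^k(0)$ converges in $C^1$ to a fixed point $\gamma\in\Gamma$.

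{\it Step 4: invariance.} Let $\rho(\eta)=G(\eta,\gamma(\eta))-\gamma(\eta^+)$. On $K_\delta$ we have $\gamma=\Phi_\gamma$. Applying the two projections gives $\tilde\Pi^s(\eta)\rho(\eta^-)=0$ and $\tilde M(\eta)\rho(\eta)=0$. So, if both $\eta$ and $\eta^+$ lie in $K_\delta$, then
\[
\big(\tilde\Pi^s(\eta^+)+L(\xi)\tilde M(\eta)\big)\rho(\eta)=0.
\]
The operator here is close to the identity. Thus $\rho=0$ near $K$, and $\sigma=\sigma_0+\gamma$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Let $h_1=\pi\circ P\circ\sigma$, which embeds a neighborhood of $K$. For $\xi$ near $K$, let $U(t,x,\xi)$ be the solution of \eqref{eq} with value $\sigma(h_1^{-2}\xi)$ at time $-2$. Then
\begin{equation}\label{U}
U(0,\cdot,\xi)=\sigma(\xi),\qquad U(t+1,x,\xi)=U(t,x,h_1\xi).
\end{equation}
By parabolic regularity, $\xi\mapsto U(\cdot,\cdot,\xi)$ is a $C^1$ map into $C^k([-1,2]\times S^1)$ for every $k$. Consider
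\[
J(t,x,\xi)=\big(t,x,U(t,x,\xi),U_x(t,x,\xi)\big).
\]
This map is injective on $[-1,2]\times S^1\times K$, by Theorem \ref{structure}(2). Its derivative is invertible there. Indeed, for $e\neq0$ the function $D_\xi U\,e$ is a nontrivial solution of the linearized equation lying in some $W_N$, so it has no multiple zero. By compactness, $J$ embeds $[-1,2]\times S^1\times\mathcal O$ for some open $\mathcal O\supset K$.

Define $V(t,\pi U(t,\cdot,\xi))=\pi U_t(t,\cdot,\xi)$. By \eqref{U}, this gives a $C^1$ field on a neighborhood of $\{(t,\pi u(t)):u\in\Lambda\}$ in $\T\times\R^2$. Its time-one map is $h_1$ near $K$.

We also need a field along $\CR_0$. Fix $s\in\R$. Differences of nearby points of $\CR_0$ lie in the continuous line bundle $W_0$. So, as in Step 1 above, the map $\pi u(s)\mapsto u(s-1)$, $u\in\CR_0$, extends to a $C^1$ map $\sigma_s:\R^2\to X$. Let $\varphi(t,\xi)$ be the solution with value $\sigma_s(\xi)$ at time $s-1$, and put
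\[
j_t(\xi)=\xi+\pi\varphi(t,\xi)-\pi\varphi(s,\xi).
\]
For $t$ near $s$, the map $j_t$ embeds a large disk and sends $\pi u(s)$ to $\pi u(t)$. So the curves $\pi u(t)$, $u\in\CR_0$, are trajectories of the $C^1$ field $(\partial_tj_t)\circ j_t^{-1}$ for these $t$. Glue these fields by a partition of unity on $\T$.

The compact subsets of $\T\times\R^2$ traced by $\Lambda$ and by $\CR_0$ are disjoint. Cutting off the two fields near them and adding, we obtain $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Shrink $\mathcal O$ so that $h=h_1$ and \eqref{U} hold on it. Choose compact neighborhoods $D\subset\inte D_1$ of $K$ with $D_1\cup h(D_1)\subset\mathcal O$ and $\sigma(D)\cap\CR_0=\emptyset$. Let $\chi$ be smooth, equal to $1$ on $D$ and supported in $\inte D_1$. Let $\theta$ be smooth, with $\theta(t)=0$ for $t\le\frac13$ and $\theta(t)=1$ for $t\ge\frac23$.

(1) On $[0,1]\times S^1\times D_1$ define
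\begin{align*}
U'(t,x,\xi)&=(1-\theta(t))\,U(t,x,\xi)+\theta(t)\,U(t-1,x,h'\xi),\\
r&=U'_t-U'_{xx}-f(t,x,U',U'_x),\qquad J'=(t,x,U',U'_x).
\end{align*}
Then $r=0$ unless $\frac13<t<\frac23$. If $h'=h$, then $U'=U$ by \eqref{U}. As $h'\to h$, the function $U'$ and each of its $(t,x)$-derivatives converge, in $C^1$ with respect to $(t,x,\xi)$, to those of $U$. Therefore $r\to0$ and $J'\to J$ in $C^1$. In particular, $J'$ is an embedding, and the derivative of its inverse is uniformly bounded.

Set $g=(\chi r)\circ(J')^{-1}$ on the image of $J'$, and $g=0$ elsewhere for $t\in[0,1]$. Extend $g$ periodically in $t$. Then $g$ is $C^1$, its support lies in a fixed compact set, and $\|g\|_{C^1}\to0$. Let $f'=f+g$. For $\xi\in D$, the function $U'(\cdot,\cdot,\xi)$ solves the equation with nonlinearity $f'$. It equals $\sigma(\xi)$ at $t=0$ and $\sigma(h'\xi)$ at $t=1$. This proves (1).

(2) By upper semicontinuity, $\CR(f')$ splits into a compact invariant part near $\CR_0$ and a compact invariant part $\Lambda'$ near $\Lambda$. Use the coordinates $u=\sigma(\xi)+w$, and let $G'$ be the $Y$-component of $P_{f'}$. By (1), $G'(\xi,0)=0$ on $D$. So a full orbit $(\xi_k,w_k)$ in $\Lambda'$ satisfies
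\begin{equation}\label{normal}
w_{k+1}=L_kw_k,\qquad L_k=\int_0^1D_wG'(\xi_k,sw_k)\,ds.
\end{equation}
Let $\zeta_k\in K$ be nearest to $\xi_k$, and recall that $\sigma$ and $\sigma_0$ agree to first order on $K$. As $h'\to h$, we have $L_k-L(\zeta_k)\to0$ and $\zeta_{k+1}-h_0\zeta_k\to0$, uniformly in $k$ and in the orbit. Consequently
\[
w_k=\mathcal L_{\zeta_k}(w_{k-1},w_{k+1})+o(1)\sup_j\|w_j\|.
\]
By \eqref{adapt}, $w_k=0$ for all $k$. Hence $\Lambda'\subset\sigma(\inte D)$. Since $P_{f'}|_{\Lambda'}$ is chain recurrent, $\Lambda'\subset\sigma(\CR_D(h'))$. Conversely, $\sigma(\CR_D(h'))$ is a compact invariant chain recurrent set which stays a fixed distance away from $\CR_0$. So it lies in $\Lambda'$. Taking $h'=h$ gives $\CR_D(h)=K$.

(3) Along an orbit in $\Lambda'$, the derivative of $P_{f'}$ is block triangular in these coordinates, with diagonal blocks $Dh'(\xi_k)$ and $L_k$. By the roughness of dichotomies \cite[Section 7.6]{He}, the sequence $L_k$ has an exponential dichotomy with uniform constants. So every bounded solution of the linearization is tangent to the surface. Next, a dichotomy on $\Z$ is equivalent to the unique solvability of the inhomogeneous equation in bounded sequences \cite[Section 7.6]{He}. Solving first for the $Y$-component, we see that the triangular system has a dichotomy whenever $Dh'(\xi_k)$ has one. Both assertions follow.
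\end{proof}

\section{Generic Dynamics and Stability}

We can now prove the main results of the paper.

\begin{theorem}\label{closing}
{\rm(1)} Let $f\in\FF$ be smooth, and let $u$ be a recurrent point of $P_f$. Then there are $f'\in\FF$ arbitrarily close to $f$ such that $P_{f'}$ has a periodic point arbitrarily close to $u$.

{\rm(2)} For $f$ in a residual subset of $\FF$, the hyperbolic periodic points are dense in $\CR(f)$.
\end{theorem}

\begin{theorem}\label{palis}
{\rm(1)} The set of $f$ for which $\CR(f)$ is hyperbolic or $P_f$ has a homoclinic tangency is dense in $\FF$.

{\rm(2)} The following two subsets of $\FF$ are open and disjoint, and their union is dense:
\begin{itemize}
\item[{\rm(i)}] the set of $f$ for which $\CR(f)$ consists of finitely many hyperbolic periodic orbits, so that every orbit of $P_f$ converges to one of them;
\item[{\rm(ii)}] the set of $f$ for which $P_f$ has a transverse homoclinic orbit.
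\end{itemize}
\end{theorem}

\begin{theorem}\label{stab}
Let $f\in\FF$ be smooth. Suppose that $P_{f'}|_{\CR(f')}$ is topologically conjugate to $P_f|_{\CR(f)}$ for all $f'$ in a neighborhood of $f$. Then $\CR(f)$ is hyperbolic.
\end{theorem}

Two lemmas are needed. The first one takes care of $\CR_0$.

\begin{lemma}\label{prep}
The smooth $f$ for which $\CR_0$ consists of finitely many hyperbolic periodic orbits are dense in $\FF$. For such $f$, the part of $\CR(f')$ near $\CR_0$ in Theorem \ref{realize} is also a finite union of hyperbolic periodic orbits.
\end{lemma}

\begin{proof}
Let $f$ be smooth and put $f_s=f+s\chi$. Here $\chi$ is smooth, compactly supported, and equal to $1$ near the $1$-jets of all solutions in the attractors of the equations near $f$. For $k\ge1$, consider the smooth map $\Theta(u,s)=P_{f_s}^k(u)-u$. Restrict attention to those zeros at which $DP^k_{f_s}(u)|_{F_0}$ has spectral radius less than $1$. They form a relatively open set. At such a zero, the remaining multiplier $\mu$ belongs to $W_0$ and is positive.

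If $\mu\ne1$, then $D_u\Theta$ is invertible. If $\mu=1$, its range is the hyperplane $F_0$. By the maximum principle, $\partial_s\Theta$ is a positive function, so it does not lie in $F_0$. Thus $D\Theta$ is onto in both cases, and these zeros form a smooth one-dimensional manifold. The critical points of the function $s$ on it are those with $\mu=1$. By Sard's theorem, for almost every small $s$, every $0$-contracting periodic orbit of $P_{f_s}$ is hyperbolic. By Theorem \ref{structure}(3) and compactness, the set $\CR_0$ of $f_s$ is then finite. The last assertion follows from Section 2.1.
\end{proof}

The second lemma is a local form of the theorem of Pujals and Sambarino. The global statement is not enough, because a tangency of $h'$ whose orbit leaves $D$ has no meaning for \eqref{eq}. The proof follows the reduction in \cite{PS}, and we include it to show that it stays in $D$.

\begin{lemma}\label{localPS}
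Let $h$ be a diffeomorphism as in Section 2.3, and let $D$ be compact with $\CR_D(h)\subset\inte D$. Then there are diffeomorphisms $h'$ arbitrarily close to $h$ such that $\CR_D(h')$ is hyperbolic or contains an orbit of homoclinic tangency.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be a small open neighborhood of $h$ in which the second alternative never occurs. We find an element of $\mathcal V$ satisfying the first. Take $\mathcal V'$ and $m$ from (S5), with $\mathcal V'$ open. Then all saddle orbits in $D$ of period at least $m$, for all elements of $\mathcal V'$, are $m$-dominated.

Choose $h_*\in\mathcal V'$ generic as in (S3). Its periodic orbits in $D$ are hyperbolic and dense in $\CR_D(h_*)$. Let $Q$ be the set of nonisolated points of $\CR_D(h_*)$. Each $\xi\in Q$ is a limit of points of periodic orbits $O_k\subset\inte D$ whose periods tend to infinity.

We claim that, along a subsequence, $O_k$ is a saddle orbit of a diffeomorphism $h_k$, with $h_k\to h_*$. This is clear if infinitely many $O_k$ are saddles. Otherwise, by (S4), perturbations of the derivative of size tending to zero make infinitely many $O_k$ nonhyperbolic. If the resulting multipliers are not real, their product is $1$. As the periods tend to infinity, they can be made real by inserting rotations with angles tending to zero \cite[Lemme 6.6]{BC1}. In either case a further, arbitrarily small, change gives a saddle, and (S2) proves the claim. Passing to the limit, we see that $Q$ has an $m$-dominated splitting.

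Outside any neighborhood of $Q$, the set $\CR_D(h_*)$ has finitely many points, and they lie on isolated hyperbolic periodic orbits. Choose a $C^2$ diffeomorphism $\tilde h$ very close to $h_*$ whose periodic orbits are all hyperbolic. By upper semicontinuity, $\CR_D(\tilde h)$ is the disjoint union of finitely many hyperbolic periodic orbits and a compact invariant set with a dominated splitting. Remove from the latter all sinks and sources, which are isolated in it. This leaves a compact invariant set $Q_1$.

Apply (S6) to the intersection of $Q_1$ with the nonwandering set. The finitely many circles which arise are normally attracting or repelling, so they are open and closed in $\CR_D(\tilde h)$. Let $Q_2$ be the rest of $Q_1$. Every invariant measure on $Q_2$ is carried by a hyperbolic set of saddle type. As $Q_2$ has a dominated splitting, it is itself hyperbolic of saddle type.

There are only finitely many sinks and sources in $\CR_D(\tilde h)$. Otherwise their orbits would accumulate on a subset of $Q_2$, whereas all periodic orbits near $Q_2$ are saddles. So $\CR_D(\tilde h)$ is the disjoint union of a hyperbolic set and the circles. Finally, make a $C^1$-small perturbation which preserves the circles and makes their return maps Morse--Smale. By normal hyperbolicity, upper semicontinuity and the robustness of hyperbolicity, the resulting $h'\in\mathcal V$ has a hyperbolic set $\CR_D(h')$.
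\end{proof}

\begin{proof}[Proof of Theorem \ref{closing}]
(1) If $u\in\CR_0$, it is already periodic. Otherwise $\pi u$ is recurrent for $h$, and its orbit closure lies in $K$. By (S1), some $h'$ close to $h$ has a periodic orbit in $D$ passing close to $\pi u$. Now apply Theorem \ref{realize}(1).

(2) Let $\mathcal G_j$ be the set of $f$ such that every point of $\CR(f)$ is at distance less than $1/j$ from a hyperbolic periodic point. By compactness, finitely many periodic points suffice. They persist and $\CR$ is upper semicontinuous, so $\mathcal G_j$ is open.

Take $f$ as in Lemma \ref{prep}, and take $h'$ close to $h$ and generic as in (S3). Since $\CR_D(h')\subset\inte D$, the periodic orbits contained in $D$ are dense in $\CR_D(h')$. By Theorem \ref{realize}, the periodic points of the corresponding $f'$ are all hyperbolic, and they are dense in $\CR(f')$. Such $f'$ are dense in $\FF$ and lie in every $\mathcal G_j$. Hence $\bigcap_j\mathcal G_j$ is residual.
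\end{proof}

\begin{proof}[Proof of Theorem \ref{palis}]
(1) Take $f$ as in Lemma \ref{prep} and $h'$ as in Lemma \ref{localPS}, and apply Theorem \ref{realize}.

(2) The two sets are disjoint, and they are open by Section 2.1. The convergence in (i) holds because an $\omega$-limit set is a chain transitive subset of $\CR(f)$. To prove density, take $f$ and $h'$ as in (1). There are three cases.

If $\CR_D(h')$ is hyperbolic and finite, then $f'$ satisfies (i).

If it is hyperbolic and infinite, then periodic points are dense in it by the shadowing lemma. So it contains distinct saddle orbits which pass arbitrarily close to each other. Their local stable and unstable manifolds form a transverse cycle in $\inte D$, and the inclination lemma gives a transverse homoclinic orbit in $D$.

If it contains a tangency, an arbitrarily small perturbation of $h'$ turns it into a transverse homoclinic orbit in $D$.

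In the last two cases, Theorem \ref{realize}(3) gives a nonlinearity near $f$ which satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
The proof of Theorem \ref{closing}(2) gives $f'$ arbitrarily close to $f$ whose periodic points are hyperbolic and dense in $\CR(f')$. In particular, $P_{f'}$ has finitely many periodic points of each period. By the conjugacies, periodic points are dense in $\CR(f)$, and
\begin{equation}\label{finite}
\text{every equation near $f$ has finitely many periodic points of each period.}
\end{equation}

We first show that $\CR_0$ is hyperbolic. Otherwise some periodic solution $q$ in $\CR_0$, of least integer period $k$, has multiplier $1$ on $W_0$. Let $v>0$ be the corresponding $k$-periodic solution of the linearization. Then $q+sv$ solves \eqref{eq} up to a smooth error $r(t,x,s)=O(s^2)$. For a cutoff function $\chi$ on $\R^2$ equal to $1$ near the origin, put
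\[
g_0(t,x,u,p)=\chi\Big(\frac{u-q}{\delta},\frac{p-q_x}{\delta}\Big)\,r\Big(t,x,\frac{u-q}{v}\Big),\qquad
g(t,\cdot)=\sum_{j=0}^{k-1}g_0(t+j,\cdot).
\]
By Theorem \ref{structure}(2), the summands have disjoint supports for small $\delta$. Moreover, $\|g\|_{C^1}=O(\delta)$. For all small $s$, the function $q+sv$ solves the equation with nonlinearity $f+g$. This contradicts \eqref{finite}. So $\CR_0$ is a finite union of hyperbolic periodic orbits.

By Theorem \ref{realize}(3), it remains to show that $K$ is hyperbolic for $h$. We follow Ma\~n\'e \cite{Ma}. By \eqref{finite}, (S2) and Theorem \ref{realize}(1), all periodic orbits in $D$ of all $h'$ near $h$ are hyperbolic. Periodic points are dense in $K$. So, by (S2) and (S4), $K$ consists of finitely many sinks and sources, together with the closure $Q$ of its saddles, which has a dominated splitting $E\oplus F$.

Suppose that $E$ is not uniformly contracted. Then some ergodic measure $\mu$ on $Q$ has exponent $\lambda_E\ge0$ along $E$. If $\lambda_E>0$, both exponents are positive. The Cauchy sequence argument at the end of the proof of Lemma \ref{alt} then shows that $\mu$ is carried by a source, which is impossible in $Q$. If $\lambda_E=0$, then (S1) gives periodic orbits in $D$ of diffeomorphisms $h_k\to h$ which converge to $\mu$ and to its support. They inherit the dominated splitting, so one of their exponents tends to $0$. Multiplying the derivatives along them by scalars tending to $1$ and using (S2), we obtain nonhyperbolic periodic orbits in $D$ for diffeomorphisms near $h$. This is again impossible.

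Thus $E$ is uniformly contracted. The same argument for $h^{-1}$ shows that $F$ is uniformly expanded, so $K$ is hyperbolic.
\end{proof}

\end{document}
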